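\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fvect}{\mathfrak{vect}}
\newcommand{\fsvect}{\mathfrak{svect}}
\newcommand{\fMe}{\mathfrak{Me}}
\newcommand{\uN}{\underline{N}}
\newcommand{\un}{\underline{n}}
\newcommand{\uinf}{\underline{\infty}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
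\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Simple linearly compact modular Lie algebras]
{Simple infinite dimensional modular Lie algebras as prolongs of
finite dimensional ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over algebraically closed fields of characteristic $p>3$, the simple
infinite dimensional linearly compact Lie algebras are classified.
They are the Witt, special, Hamiltonian, contact and (for $p=5$)
Melikyan algebras whose shearing parameter has an infinite
coordinate. For every $p>0$, each simple linearly compact Lie algebra
is shown to be a prolong of a finite dimensional simple subalgebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Throughout, $\K$ is an algebraically closed field of characteristic
$p>0$. For modular Lie algebras we follow \cite{S, PS}; for complete
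and partial prolongs, see \cite{Shch, BGL}. We write $\fg^{(i)}$ for
the $i$th derived algebra of $\fg$, and $\fg^{(\infty)}$ for the
intersection of all $\fg^{(i)}$. A topological Lie algebra is
\emph{linearly compact} if its space is a product of discrete copies
of $\K$. It is \emph{simple} if it is not abelian and has no non-zero
proper closed ideals.

A \emph{transitive pair} $(L,L_0)$ consists of a linearly compact Lie
algebra $L$ and an open subalgebra $L_0$ containing no non-zero ideal
of $L$. Its \emph{canonical filtration} is
\[
L_{-1}=L,\qquad L_{j+1}=\{y\in L_j\mid [y,L]\subset L_j\}\quad
\text{for } j\geq 0.
\]
We call a subalgebra $F\subset L$, closed or not, \emph{$r$-dense} if
$F+L_r=L$. A simple $L$ has proper open subalgebras, and each of them
gives a transitive pair.

In modern terms, \'E.~Cartan's problem is to
\begin{equation}\label{problem}
\text{\textbf{classify simple infinite dimensional linearly compact
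Lie algebras}.}
\end{equation}
Over $\mathbb{C}$, the answer consists of four series of vectorial
Lie algebras \cite{C, GQS}; for Lie superalgebras, see \cite{K3,
LSh}. Kostrikin and Shafarevich \cite{KS} carried these series over
to $p>0$ by means of divided powers. The \emph{finite dimensional}
simple Lie algebras were eventually classified for $p>3$ by Block,
Wilson, Strade and Premet, see \cite{S, PS}.

As far as we know, problem \eqref{problem} has not been solved for
any $p>0$. Leites and Shchepochkina discuss it as an open problem in
\cite{LSh}. The classical proofs do not carry over, since the linear
algebra $L_0/L_1$ need not be reductive even if it acts irreducibly
on $L/L_0$. The closest earlier results assume some of the structure
in advance. Kac \cite{K1} classified finite dimensional graded
algebras whose null component is classical reductive. Kac \cite{K2}
and Wilson \cite{W} described the finite dimensional filtered
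algebras whose graded algebras are of Cartan type. For $p>7$,
Bahturin and Strade \cite{BS} described the simple \emph{locally
finite} Lie algebras whose classical simple factors have bounded
dimension.

\subsection{Classification: The list and the results}
Our starting point is the method of Bouarroudj, Grozman and Leites
\cite{BGL}. They keep the lower components of a finite dimensional
simple algebra and prolong them. Some of their prolongs come in
series, because certain coordinates of the shearing parameter turn
out to be unconstrained. We show that this is the only source of
infinite dimensional simple Lie algebras, provided finitely many
positive components are kept too.

For a shearing parameter $\uN\in(\mathbb{N}\cup\{\infty\})^m$, let
$\cO(m;\uN)$ be the algebra of \emph{formal series} in the divided
powers $x^{(a)}$, where $a_i<p^{N_i}$. Let $\Omega^e(m;\uN)$ be the
space of $e$-forms with coefficients in $\cO(m;\uN)$. Let $\omega_0$
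be either the volume form $dx_1\wedge\dots\wedge dx_m$ (then
$e=m\geq3$) or the symplectic form $\sum_{i\leq l} dx_i\wedge
dx_{l+i}$ (then $e=2$ and $m=2l$). A closed $e$-form $\omega$ is
\emph{admissible for $\uN$} if $\omega=\varphi\omega'$, where
\[
\begin{gathered}
\omega'\in\Omega^e(m;\uN),\qquad \omega'(0)=\omega_0,\\
\varphi\in\cO(m;\uinf),\qquad \varphi(0)=1,\qquad
\varphi^{-1}d\varphi\in\Omega^1(m;\uN).
\end{gathered}
\]
Such a form remains admissible when $\uN$ is increased. We denote by
$\cX(\uN)$ any algebra of the following table.
\[
\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|c|}
\hline $\cX(\uN)$&description&depth\\ \hline\hline
$\fvect(m;\uN)$&all fields $\sum f_i\partial_i$ with
$f_i\in\cO(m;\uN)$&1\\ \hline
$\fsvect_\omega(m;\uN)$&the fields preserving an admissible volume
form $\omega$&1\\ \hline
$\fh_\omega(m;\uN)$&the fields preserving an admissible symplectic
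form $\omega$&1\\ \hline
$\fk(m;\uN)$&the contact fields $K_f$ with $f\in\cO(m;\uN)$, for odd
$m\geq3$&2\\ \hline
$\fMe(\uN)$&the Melikyan algebra, for $p=5$ and $m=2$&3\\ \hline
\end{tabular}
\]
As a space, $\fMe(\uN)=\fvect(2;\uN)\oplus\cO(2;\uN)\oplus
\widetilde{\fvect}(2;\uN)$. Its bracket is given by the same formulas
as for finite $\uN$, see \cite[\S4.3]{S}.

\begin{Theorem}\label{main}
Let $p>3$. An infinite dimensional linearly compact Lie algebra over
$\K$ is simple if and only if it is topologically isomorphic to the
closure of $\cX(\uN)^{(2)}$ for some $\cX(\uN)$ in the table with at
least one $N_i=\infty$.

For the series $\fvect$, $\fk$ and $\fMe$, this closure is $\cX(\uN)$
itself. For $\fsvect$ and $\fh$, it is open in $\cX(\uN)$, and
$\omega$ can be chosen admissible for some finite $\un\leq\uN$.
\end{Theorem}

The main step does not depend on the characteristic or on any
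classification.

\begin{Theorem}\label{approx}
Let $p>0$ be arbitrary, $L$ a simple infinite dimensional linearly
compact Lie algebra, and $L_0$ a proper open subalgebra.

\textup{(a)} For every $r$, the algebra $L$ has a finite dimensional
simple $r$-dense subalgebra $S$.

\textup{(b)} If $r$ is large enough, then $\gr L$ is the partial
Cartan prolong of $\bigoplus_{j<r}\gr_jS$, and $L$ is the largest
transitive algebra in which $S$ is $r$-dense. Precisely, let $S$ be
$r$-dense in a transitive pair $(L',L'_0)$ with $S\cap L'_0=S\cap
L_0$. Then there is a continuous embedding $\psi\colon L'\to L$ with
$\psi(L'_0)\subset L_0$ and $\psi(s)-s\in L_r$ for all $s\in S$. This
property determines $L$ up to isomorphism.
\end{Theorem}

\begin{Corollary}\label{graded}
Let $p>3$. Let $\fg=\bigoplus_{i\geq-d}\fg_i$ be an infinite
dimensional $\mathbb{Z}$-graded Lie algebra with finite dimensional
components and without non-zero proper graded ideals. Then
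$\prod_i\fg_i$ is one of the algebras of Theorem \ref{main}.
\end{Corollary}

\begin{Remark}
Theorem \ref{approx}(a) fails over $\mathbb{C}$ already for vector
fields on the line. For $p=2$ and $3$, Theorem \ref{approx} shows
that every solution of \eqref{problem} is a prolong of a finite
dimensional simple Lie algebra. We obtain no list for these $p$,
since the finite dimensional one is unknown. We do not determine
which forms $\omega$ give isomorphic algebras; for normal shapes of
the forms with finite shearing parameter, see \cite{Sk, S}.
\end{Remark}

The proofs occupy the subsections below. We first cut out finite
dimensional subalgebras of $L$ as kernels of derivations, and show
that their minimal ideals are simple. For $p>3$, we recognize these
ideals by the finite dimensional classification. We then let their
large shearing coordinates go to infinity and identify the result
with $L$.

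Three tools are borrowed. The use of $p$-polynomials in $\ad x$ goes
back to Jacobson \cite{J}. The approach to linearly compact algebras
through open subalgebras and the dual module is Guillemin's \cite{G}.
Lemma \ref{stab} is a version of the Spencer cohomology argument of
Guillemin and Sternberg \cite{GS}.

\section{Descriptions and proofs}

\subsection{A description of transitive pairs}\label{pairs}
We use the following standard properties of linearly compact spaces,
which hold over any field, see \cite{G}. Continuous linear maps send
closed subspaces to closed ones, and continuous linear bijections are
homeomorphisms. A closed subspace $U\subset L$ is determined by its
annihilator $U^\perp$ in the continuous dual $L^*$. A decreasing
sequence of open subspaces with zero intersection is a base of
neighborhoods of $0$.

Let $U$ be a proper open subspace of a linearly compact Lie algebra.
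Then $\{y\in U\mid [y,U]\subset U\}$ is a subalgebra. It is open,
because $[U',U']\subset U$ for some open $U'\subset U$, and $\dim
U/U'<\infty$. So proper open subalgebras exist.

Let $(L,L_0)$ be a transitive pair. The $L_j$ are open,
$[L_i,L_j]\subset L_{i+j}$ (we set $L_{-2}=L$), and $\bigcap L_j=0$.
Hence $L=\varprojlim L/L_j$. If $F$ is $0$-dense, then
\begin{equation}\label{filt}
L_{j+1}=\{y\in L_j\mid [y,F]\subset L_j\}\quad\text{for } j\geq0.
\end{equation}
Therefore no non-zero ideal of $F$ lies in $L_0$. Moreover, if a
homomorphism $\theta\colon\fa\to L$ has $0$-dense image, then the
$\theta^{-1}(L_j)$ form the canonical filtration of
$(\fa,\theta^{-1}(L_0))$.

Set $\fg_j=L_j/L_{j+1}$ and $V=\fg_{-1}$. The space $V$ acts on $\gr
L=\bigoplus\fg_j$ by commuting operators of degree $-1$. No non-zero
element of $\fg_j$, where $j\geq0$, is killed by $V$. Dually,
\[
M=\bigoplus\fg_j^*
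\]
is a graded module over the polynomial ring $\Sym(V)$ generated by
$\fg_{-1}^*$. In particular, $h(j)=\dim L/L_j$ is a polynomial in $j$
for large $j$. We call its degree the \emph{growth} of the pair. If
$\dim L=\infty$, then $\fg_j\neq0$ for all $j\geq-1$.

\begin{Lemma}\label{basic}
\textup{(a)} A Lie algebra endomorphism $\theta$ of $L$ such that
$\theta y-y\in L_0$ for all $y\in L$ is bijective and continuous.

\textup{(b)} Let $\dim L=\infty$ and let $F$ be a $0$-dense
subalgebra. There are $x\in F$ and $j_0\geq0$ such that
$[x,L_{j+1}]=L_j$ for all $j\geq j_0$.
\end{Lemma}

\begin{proof}
(a) The image of $\theta$ is $0$-dense and $\theta^{-1}(L_0)=L_0$.
Hence $\theta^{-1}(L_j)=L_j$ for all $j$. So $\theta$ induces
injective, and therefore bijective, maps of the finite dimensional
spaces $L/L_j$.

(b) Since $\K$ is infinite, some $v\in V$ lies in no associated prime
of $M$ other than the ideal generated by $V$. The kernel of $v$ on
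$M$ is then finite dimensional. Thus $[v,\fg_{j+1}]=\fg_j$ for all
large $j$. Lift $v$ to $x\in F$ and use successive approximations.
\end{proof}

\subsection{Constructing finite dimensional subalgebras}
Simplicity is not needed at this step.

\begin{Proposition}\label{finite}
For every $r\geq0$, every transitive pair $(L,L_0)$ has a finite
dimensional $r$-dense subalgebra.
\end{Proposition}

\begin{proof}
We use induction on the growth $d$. If $d=0$, then $\dim L<\infty$.
Let $d>0$, take $x$ and $j_0$ from Lemma \ref{basic}(b), and set
$X=\ad x$. Operators on $L$ act on $L^*$ from the right, by
composition.

For a non-zero $\lambda\in L^*$, let $\ord\lambda$ be the largest $j$
such that $\lambda(L_j)\neq0$. If $\ord\lambda\geq j_0$, then
$\ord(\lambda X)=\ord\lambda+1$. Hence, for every non-zero polynomial
$f$,
\begin{equation}\label{order}
\ord(\lambda f(X))=\ord\lambda+\deg f\qquad\text{if }
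\ord\lambda\geq j_0.
\end{equation}
So the torsion submodule $T$ of the $\K[X]$-module $L^*$ lies in the
finite dimensional space $L_{j_0}^\perp$. The operators
$X,X^p,X^{p^2},\dots$ are linearly dependent on $T$. Choose a
non-trivial linear combination $Y=\sum a_iX^{p^i}$ that kills $T$. It
is a continuous derivation of $L$.

The finite dimensional spaces
\[
E_k=\{\lambda\in L^*\mid \lambda Y^i\in L_{j_0}^\perp\ \text{ for }
0\leq i\leq k\}
\]
decrease, so they stabilize at some $E_c$. This space is $Y$-stable
and finite dimensional, hence $E_c\subset T$. Thus, for every
$\lambda\notin T$, there is $i\leq c$ with $\ord(\lambda Y^i)\geq
j_0$. By \eqref{order}, we get $\ord(\lambda Y^k)\geq r$ for all
$k\geq r+c$. Take such a $k$ that is a power of $p$, and set $D=Y^k$.
This is again a derivation.

We have shown that $\lambda D=0$ if $\lambda\in T$, and $\lambda
D(L_r)\neq0$ if $\lambda\notin T$. So the closed subspaces $D(L_r)$
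and $D(L)$ both have annihilator $T$, whence
\[
D(L_r)=D(L)\supset L_{j_0}.
\]
Therefore the closed subalgebra $C=\ker D$ is $r$-dense. By
\eqref{filt}, $(C,C\cap L_0)$ is a transitive pair with canonical
filtration $C\cap L_j$.

Let $s$ be the degree of $D$ as a polynomial in $X$, and let $j\geq
j_0+s$. Then $D$ induces a map $L/L_j\to L/L_{j-s}$. Its kernel
contains $C/(C\cap L_j)$, and its image contains $L_{j_0}/L_{j-s}$.
Hence
\[
\dim C/(C\cap L_j)\leq h(j)-h(j-s)+h(j_0),
\]
so the growth of $C$ is less than $d$. By induction, $C$ has a finite
dimensional subalgebra $F$ with $F+(C\cap L_r)=C$. Then $F+L_r=L$.
\end{proof}

\subsection{Constructing simple subalgebras}
In this subsection, $L$ is simple and infinite dimensional. For a
subalgebra $F$ and $y\in F$, let $I_\nu(y)$ be the span of the
elements $[a_1,[a_2,\dots[a_i,y]\dots]]$, where $a_1,\dots,a_i\in F$
and $0\leq i\leq\nu$.

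\begin{Lemma}\label{uniform}
For every $r\geq0$, there is $\nu=\nu(r)$ such that
\[
I_\nu(y)+L_r=L
\]
for every $(r+\nu)$-dense subalgebra $F$ and every $y\in F\setminus
L_0$. In particular, every non-zero ideal of such an $F$ is
$r$-dense.
\end{Lemma}

\begin{proof}
The submodules of $L^*$ are the annihilators of closed ideals, so
$L^*$ is an irreducible $U(L)$-module. Let us show that its
endomorphisms are scalars. Any of them is the transpose of a
continuous map $\theta\colon L\to L$ such that
$\theta[a,b]=[a,\theta b]=[\theta a,b]$. With $x$ and $j_0$ as in
Lemma \ref{basic}(b),
\[
\theta(L_{j_0})=\theta[x,L_{j_0+1}]=[\theta x,L_{j_0+1}]\subset
L_{j_0}.
\]
Let $c$ be an eigenvalue of $\theta$ on $L/L_{j_0}$. The image of
$\theta-c$ is a proper closed ideal, so $\theta=c$.

Let $\lambda_1,\dots,\lambda_s$ be a basis of $L_r^\perp$, and
$\mu_1,\dots,\mu_b$ a basis of $L_0^\perp$. By Jacobson's density
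theorem, there are $u_{ik}\in U(L)$ with
$u_{ik}\lambda_l=\delta_{il}\mu_k$. Choose $\nu$ so that all $u_{ik}$
lie in the $\nu$th term $U_\nu$ of the standard filtration of $U(L)$.
Then $U_\nu\lambda\supset L_0^\perp$ for every non-zero $\lambda\in
L_r^\perp$.

Suppose a non-zero $\lambda\in L_r^\perp$ vanishes on $I_\nu(y)$. For
$i\leq\nu$, the value of $\lambda$ at $[a_1,\dots[a_i,y]\dots]$
depends only on the classes of $a_1,\dots,a_i$ modulo $L_{r+\nu}$.
Since $F$ is $(r+\nu)$-dense, all of $U_\nu\lambda$ vanishes at $y$.
So $y\in L_0$, a contradiction. The last claim follows because a
non-zero ideal of $F$ does not lie in $L_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}(a)]
We may increase $r$, so assume $[L,L]\not\subset L_{r-1}$. Then no
$r$-dense subalgebra is abelian. Set $r'=r+\nu(r)$ and
$r''=r'+\nu(r')$. By Proposition \ref{finite}, there is a finite
dimensional $r''$-dense subalgebra $F$. Let $S$ be a minimal ideal of
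$F$, and $J$ a minimal ideal of $S$.

By Lemma \ref{uniform}, $S$ is $r'$-dense and $J$ is $r$-dense. Hence
$J$ is not abelian, and so $J=[J,J]$. Now
\[
[F,J]\subset[[F,J],J]\subset[S,J]\subset J.
\]
Therefore $J=S$, and $S$ is simple.
\end{proof}

\subsection{Constructing homomorphisms from approximate ones}
Let $(L,L_0)$ be any transitive pair. The Spencer complex
$\Hom(\Lambda^\bullet V,\gr L)$ computes the cohomology of the
abelian Lie algebra $V$ with coefficients in $\gr L$. It is the
graded dual of the Koszul complex of the finitely generated
$\Sym(V)$-module $M$, so its cohomology is finite dimensional.

Let $\rho=\rho(L,L_0)$ be the least non-negative integer such that,
for all $k\geq\rho$, every $1$- or $2$-cocycle with values in $\fg_k$
is a coboundary. For $1$-cocycles, this says that
\begin{equation}\label{prolong}
\fg_{k+1}=\{A\in\Hom(V,\fg_k)\mid [u,Av]=[v,Au]\text{ for }u,v\in V\}
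\quad\text{if }k\geq\rho.
\end{equation}

\begin{Lemma}\label{stab}
Let $\fa$ be a Lie algebra, $r\geq\rho$, and $\pi\colon\fa\to L$ a
linear map such that $\pi(\fa)+L_0=L$ and
\[
c(a,b):=[\pi a,\pi b]-\pi[a,b]\in L_r\quad\text{for all }a,b\in\fa.
\]
Then there is a homomorphism $\psi\colon\fa\to L$ with $\psi a-\pi
a\in L_{r+1}$ for all $a\in\fa$.
\end{Lemma}

\begin{proof}
Suppose $c$ takes values in $L_k$, where $k\geq r$. Let $\bar c$ be
its image in $\fg_k$, and let $\bar a\in V$ be the class of $\pi a$.
The Jacobi identities in $\fa$ and $L$ give
\[
\sum_{\mathrm{cyclic}}[\pi a,c(b,d)]=-\sum_{\mathrm{cyclic}}
c(a,[b,d])\in L_k,
\]
whence
\begin{equation}\label{cocycle}
[\bar a,\bar c(b,d)]+[\bar b,\bar c(d,a)]+[\bar d,\bar c(a,b)]=0
\quad\text{in }\fg_{k-1}.
\end{equation}
Write $\fa=V\oplus\fa_0$ as a space, where $\fa_0=\pi^{-1}(L_0)$.
Equation \eqref{cocycle} has three consequences.

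(i) If $b,d\in\fa_0$, then $V$ kills $\bar c(b,d)$, so $\bar
c(b,d)=0$.

(ii) If $d\in\fa_0$, then $v\mapsto\bar c(v,d)$ is a $1$-cocycle on
$V$. So $\bar c(v,d)=[v,\eta d]$ for a unique $\eta d\in\fg_{k+1}$,
which depends linearly on $d$.

(iii) The restriction of $\bar c$ to $V$ is a $2$-cocycle. So it is
the coboundary of some $\eta\colon V\to\fg_{k+1}$.

Together, (i)--(iii) give $\bar c(a,b)=[\bar a,\eta b]-[\bar b,\eta
a]$ for all $a,b\in\fa$. Lift $\eta$ to a linear map $\fa\to L_{k+1}$
and replace $\pi$ by $\pi-\eta$. The new $c$ takes values in
$L_{k+1}$. Repeating this for $k=r,r+1,\dots$, we get a sequence of
maps converging to the required $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}(b)]
Let $r>\rho$. Since $\gr_jS=\fg_j$ for $j<r$, the first claim is
\eqref{prolong}.

Given $(L',L'_0)$, we have $S\cap L'_j=S\cap L_j$ for all $j$ by
\eqref{filt}. Choose a linear projection $\pi\colon L'\to S$ with
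$y-\pi y\in L'_r$ for all $y$. Then $[\pi a,\pi b]-\pi[a,b]$ lies in
$S\cap L'_{r-1}\subset L_{r-1}$. Lemma \ref{stab} gives a
homomorphism $\psi\colon L'\to L$ congruent to $\pi$ modulo $L_r$.
Its image is $0$-dense and $\psi^{-1}(L_0)=L'_0$. Hence
$\psi^{-1}(L_j)=L'_j$ for all $j$, so $\psi$ is injective and
continuous.

If $L'$ has the same universal property, we get embeddings in both
directions. Both composites are bijective by Lemma \ref{basic}(a).
\end{proof}

\subsection{A description of $\cX(\uN)$}
From now on, $p>3$. We use the finite dimensional classification in
the following form, see \cite{PS} and \cite{S}. The description of
the algebras of Cartan type by forms is due to Kac \cite{K2} and
Wilson \cite{W}; for the reduction of contact forms to the standard
one, see \cite{Sk}.

\begin{Theorem}[Block, Wilson, Strade, Premet]\label{BWSP}
Every finite dimensional simple Lie algebra over $\K$ is either
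classical or isomorphic to $\cX(\un)^{(\infty)}$ for some $\cX(\un)$
in the table with finite $\un$.
\end{Theorem}

Our normalization $\omega'(0)=\omega_0$ is achieved by a linear
change of indeterminates preserving $\cO(m;\un)$, followed by a
renumbering. We also use that a classical simple Lie algebra has no
$c\neq0$ with $(\ad c)^2=0$, see \cite[\S3.1]{PS}.

Each $\cX=\cX(\uN)$ has its \emph{standard} filtration $\cX_{(j)}$,
of the depth $q$ given in the table. We write $\Gr$ for the graded
spaces associated with it. No non-zero element of $\Gr\cX$ of degree
$\geq0$ commutes with the whole negative part. Set $\cX_0=\cX_{(0)}$,
and let $\cX_j$ be the canonical filtration of the transitive pair
$(\cX,\cX_0)$. Then $\cX_{(qj)}\subset\cX_j$ for $j\geq0$, with
equality if $q=1$.

For finite $\un$, let $\fs(\un)$ be the graded algebra
$\cX(\un)^{(\infty)}$, taken with $\omega=\omega_0$ in the series
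$\fsvect$ and $\fh$. It is simple and is described as follows, see
\cite{KS} and \cite[\S\S4.2, 4.3]{S}.
\[
\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|}
\hline series&$\fs(\un)$ is spanned by\\ \hline\hline
$\fvect$, $\fMe$&all of $\cX(\un)$\\ \hline
$\fk$&the $K_f$ for all monomials $f$ except, possibly, the top one\\
\hline
$\fsvect$&the fields $D$ with $i_D\omega_0\in d\Omega^{m-2}(m;\un)$\\
\hline
$\fh$&the fields $D$ with $i_D\omega_0=df$, for all monomials $f$
except the top one\\ \hline
\end{tabular}
\]
For arbitrary $\uN$, let $\fs(\uN)$ be the union of the $\fs(\un)$
over all finite $\un\leq\uN$. It is simple too.

Consider the series $\fsvect$ and $\fh$. Let $Z(\uN)$ be the space of
fields $D\in\fvect(m;\uN)$ with polynomial coefficients such that
$i_D\omega_0$ is closed. Let $E(\uN)$ be its subspace on which
$i_D\omega_0\in d\Omega^{e-2}(m;\uN)$. We claim that
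\begin{equation}\label{EZ}
E(\uN)\subset\Gr\cX(\uN)\subset Z(\uN).
\end{equation}
The second inclusion is clear. For the first, let
$\xi\in\Omega^{e-2}(m;\uN)$ be homogeneous with $d\xi\neq0$. Since
$\omega'$ is non-degenerate, there is $D\in\fvect(m;\uN)$ such that
\[
i_D\omega'=d\xi+\varphi^{-1}d\varphi\wedge\xi,\quad\text{that is,}
\quad i_D\omega=d(\varphi\xi).
\]
This $D$ preserves $\omega$, and its leading term $D_0$ satisfies
$i_{D_0}\omega_0=d\xi$. This proves \eqref{EZ}.

Since $\fs(\un)$ is perfect, \eqref{EZ} implies that
\begin{equation}\label{compat}
\fs(\un)\subset\Gr\bigl(\cX(\un)^{(\infty)}\bigr)\quad\text{for
finite }\un.
\end{equation}
For the other three series, \eqref{compat} holds by definition. In
particular, $\cX(\un)^{(\infty)}$ is $0$-dense in $\cX(\uN)$ whenever
$\un\leq\uN$.

\begin{Lemma}\label{structure}
Fix a series, $m$, and $\uN$ with at least one $N_i=\infty$. There is
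$B\geq0$, independent of $\omega$, such that $\cX=\cX(\uN)$ has the
following properties.

\textup{(a)} $\rho(\cX,\cX_0)\leq B$.

\textup{(b)} The closure $\cS$ of $\cX^{(2)}$ is simple, contains
$\cX_B$, and lies in every non-zero closed ideal of $\cX$. For
$\fvect$, $\fk$ and $\fMe$, we have $\cS=\cX$.

\textup{(c)} Let $\un\leq\uN$ be finite, with $n_i=N_i$ whenever
$N_i<\infty$, and let $\omega$ be admissible for $\un$. For every
$t$, we have $\cX_B\subset\cX(\un)^{(\infty)}+\cX_t$ as soon as the
remaining $n_i$ exceed a bound independent of $\omega$.
\end{Lemma}

\begin{proof}
For $\fvect$, $\fk$ and $\fMe$, the description of $\fs(\un)$ shows
that $\Gr\cX=\fs(\uN)$. For $\fsvect$ and $\fh$, it shows that
$\fs(\uN)=E(\uN)$.

By the K\"unneth formula, the de Rham cohomology of the polynomial
forms in $\Omega(m;\uN)$ is the exterior algebra on the classes of
$x_i^{(p^{N_i}-1)}dx_i$, where $N_i<\infty$. The space
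$Z(\uN)/E(\uN)$ is its component of degree $e-1$. So, by \eqref{EZ},
in all five series there is $B_0$, independent of $\omega$, such that
\begin{equation}\label{high}
\Gr_j\cX=\fs(\uN)_j\quad\text{for }j\geq B_0.
\end{equation}
We take $B\geq B_0$.

(a) For $\fvect$, $\fk$ and $\fMe$, there is only one algebra to
consider. For $\fsvect$ and $\fh$, we have $\gr=\Gr$. By
\eqref{high}, the Spencer cocycles and coboundaries with values in
degrees $>B_0$ do not depend on $\omega$. So $\rho$ is bounded, and
we increase $B$ accordingly.

(b) Let $\cY\subset\cX$ be a closed subalgebra with
$\Gr\cY\supset\fs(\uN)$, and let $J$ be a non-zero closed ideal of
$\cY$. Commuting with the negative part, we find in $\Gr J$ a
non-zero element of negative degree. It lies in the simple algebra
$\fs(\uN)$, so $\Gr J\supset\fs(\uN)$. For $\fvect$, $\fk$ and
$\fMe$, this gives $J=\cX$ and proves (b).

For $\fsvect$ and $\fh$, it gives $J\supset\cX_B$ by \eqref{high}.
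Hence $\cY$ has a least non-zero closed ideal. Let $I$ be this ideal
for $\cY=\cX$, and $J$ this ideal for $\cY=I$. As $J$ is not abelian,
it is the closure of $[J,J]$. Since
$[\cX,[J,J]]\subset[I,J]\subset J$, the ideal $J$ is $\cX$-stable. So
$J=I$, and $I$ is simple.

It remains to show that $\cX^{(2)}\subset I$, for then $\cS=I$. For
$\fsvect$, the exterior algebra above has at most $m-1$ generators.
So $\dim\cX/I\leq\dim Z(\uN)/E(\uN)\leq1$, and we are done.

For $\fh$, let $\cX'$ be the closed subspace of the fields $D$ such
that $i_D\omega=d(\varphi g)$ for some $g\in\cO(m;\uN)$. The formula
\[
i_{[D,D']}\omega=d(i_Di_{D'}\omega)\quad\text{for }D,D'\in\cX
\]
shows that $\cX'\supset[\cX,\cX]$. So $\cX'$ is an ideal containing
$I$. The fields with $g(0)=0$ form a subspace of codimension at most
$1$ in $\cX'$, and their leading terms lie in $E(\uN)\subset\Gr I$.
Hence $\dim\cX'/I\leq1$, and $\cX^{(2)}\subset[\cX',\cX']\subset I$.

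(c) If the $n_i$ with $N_i=\infty$ are large enough, then
$\fs(\un)_j=\fs(\uN)_j$ for all $j<qt$. For $\fsvect$ and $\fh$,
apply \eqref{compat} and \eqref{high}. For the other series, we even
get $\cX=\cX(\un)^{(\infty)}+\cX_t$.
\end{proof}

\begin{Lemma}\label{nonnilp}
Let $S=\cX(\un)^{(\infty)}$ with $\un$ finite, and let $y\in
S\setminus\cX(\un)_0$. Then $\ad[y,z]$ is not nilpotent on $S$ for
some $z\in S$.
\end{Lemma}

\begin{proof}
The leading term $\bar y$ of $y$ has degree $-i<0$. By
\eqref{compat}, it suffices to find $\bar z\in\fs(\un)_i$ such that
$[\bar y,\bar z]$ acts non-nilpotently on the negative part of
$\fs(\un)$.

In $\fvect$, let $\bar y=\sum a_k\partial_k$ with, say, $a_1\neq0$.
For $\bar z=x_1^{(2)}\partial_1$, we get $[\bar y,\bar
z]=a_1x_1\partial_1$. In $\fsvect$, take $\bar
z=x_1^{(2)}\partial_1-x_1x_2\partial_2$. Then $[\bar y,\bar z]$ is a
linear field with eigenvalues $\pm a_1$.

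In $\fh$, differentiation along $\bar y$ maps cubic Hamiltonians onto
quadratic ones, because $p>3$. Choose $\bar z$ so that $[\bar y,\bar
z]$ has Hamiltonian $x_1x_{l+1}$.

In $\fk$, let $x_m$ be the indeterminate of degree $2$. If $i=1$, the
argument given for $\fh$ applies to the generating functions
independent of $x_m$. If $i=2$, then $\bar y$ is proportional to
$K_1$. For $\bar z=K_f$ with $f=x_m^{(2)}$, the bracket $[\bar y,\bar
z]$ is a non-zero multiple of the grading operator.

In $\fMe$, the elements $x^{(a)}\partial_k$, $x^{(a)}$ and
$x^{(a)}\tilde\partial_k$ have degrees $3|a|-3$, $3|a|-2$ and
$3|a|-1$, respectively, and $[f,\tilde D]=fD$. The case $i=3$ is that
of $\fvect$. If $i=2$, use $[1,x_1\tilde\partial_1]=x_1\partial_1$.
If $i=1$ and $\bar y=\sum a_k\tilde\partial_k$ with, say, $a_1\neq0$,
use $[x_1,\bar y]=x_1\sum a_k\partial_k$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
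The algebras listed are simple and infinite dimensional by Lemma
\ref{structure}(b). Conversely, let $L$ be simple and infinite
dimensional. Fix a proper open subalgebra $L_0$, and set
$\rho=\rho(L,L_0)$ and $\nu=\nu(2)$, see Lemma \ref{uniform}. By
Theorem \ref{approx}(a), there is a sequence of finite dimensional
simple subalgebras $S$, each $r$-dense for some $r\geq\nu+3$, with
$r\to\infty$. In particular, $\dim S\to\infty$.

\medskip
1) \emph{Choosing the series and the shearing parameter.} Let $j$ be
the largest integer such that $S\cap L_j\neq0$. Then $j\geq
r-1\geq2$. For $c\in S\cap L_j$, we have $(\ad c)^2S\subset S\cap
L_{2j-1}=0$. So $S$ is not classical, and by Theorem \ref{BWSP} we
may identify $S$ with some $\cX(\un)^{(\infty)}$.

If $y\in S\cap L_2$ and $z\in S$, then $[y,z]\in L_1$, so $\ad[y,z]$
is nilpotent on $S$. By Lemma \ref{nonnilp},
\begin{equation}\label{incl}
S\cap L_2\subset\cX(\un)_0.
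\end{equation}
Hence $m\leq\dim L/L_2$. Passing to a subsequence, we may assume that
the series and $m$ are constant, and that each $n_i$ is constant or
tends to $\infty$. Let $\uN$ be the limit of $\un$. It has an
infinite coordinate, since $\dim S\to\infty$.

For each $S$, let $\cX=\cX(\uN)$ be defined by the \emph{same} form
$\omega$ as $S$, if the series involves a form. Then $S$ is a
$0$-dense subalgebra of both $L$ and $\cX$. The number $B$ of Lemma
\ref{structure} is the same for all terms of the sequence.

\medskip
2) \emph{Comparing the two filtrations of $S$.} We claim that
\begin{equation}\label{compare}
S\cap L_{j+2}\subset\cX_j\quad\text{and}\quad S\cap\cX_{j+\nu}\subset
L_j\quad\text{for all }j\geq0.
\end{equation}
By \eqref{filt}, applied with $F=S$, both inclusions follow by
induction from the case $j=0$. For $j=0$, the first one is
\eqref{incl}.

Suppose $y\in S\cap\cX_\nu$ and $y\notin L_0$. By Lemma
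\ref{uniform}, we have $S=I_\nu(y)+(S\cap L_2)$. Both summands lie in
$\cX_0$. This is impossible, since $S$ is $0$-dense in $\cX$. So the
second inclusion holds too.

\medskip
3) \emph{Constructing homomorphisms in both directions.} Set
$t=B+\rho+\nu+3$. Using Lemma \ref{structure}(c), fix a term $S$ of
the sequence for which $r\geq t$ and $\cX_B\subset S+\cX_t$. Set
\[
L'=S+\cX_B=S+\cX_t.
\]
Since $[S,\cX_t]\subset\cX_{t-1}\subset\cX_B$, this is an open
subalgebra of $\cX$. Choose linear projections
\[
\begin{aligned}
\pi&\colon L\to S&&\text{with } y-\pi y\in L_r&&\text{for all }y\in
L,\\
\pi'&\colon L'\to S&&\text{with } y-\pi'y\in\cX_t&&\text{for all
}y\in L'.
\end{aligned}
\]
By \eqref{compare},
\[
\begin{aligned}
[\pi a,\pi b]-\pi[a,b]&\in S\cap L_{r-1}\subset\cX_{r-3},\\
[\pi'a,\pi'b]-\pi'[a,b]&\in S\cap\cX_{t-1}\subset L_{t-1-\nu}.
\end{aligned}
\]
Here $r-3\geq B\geq\rho(\cX,\cX_0)$ and $t-1-\nu\geq\rho$. So Lemma
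\ref{stab} gives homomorphisms
\[
\begin{aligned}
\beta&\colon L\to\cX&&\text{with }\beta\equiv\pi\pmod{\cX_{r-2}},\\
\alpha&\colon L'\to L&&\text{with }\alpha\equiv\pi'\pmod{L_{t-\nu}}.
\end{aligned}
\]
Observe that $\beta(L)\subset S+\cX_{r-2}\subset L'$.

\medskip
4) \emph{The map $\alpha$ is a topological isomorphism.} For $y\in
L$, we have
\[
\pi'\beta y-\pi y=(\pi'\beta y-\beta y)+(\beta y-\pi y)\in
S\cap\cX_\nu\subset L_0.
\]
Hence $\alpha\beta y\equiv\pi'\beta y\equiv\pi y\equiv y$ modulo
$L_0$. By Lemma \ref{basic}(a), $\alpha\beta$ is bijective, so
$\alpha$ is onto.

If $\alpha y=0$, then $\pi'y\in S\cap L_2\subset\cX_0$, and so
$y\in\cX_0$. Thus $\ker\alpha$ is an ideal of the $0$-dense
subalgebra $L'$ of $\cX$ that lies in $\cX_0$. Therefore
$\ker\alpha=0$.

If $y\in L'\cap\cX_\nu$, then $\pi'y\in S\cap\cX_\nu\subset L_0$, so
$\alpha y\in L_0$. By induction, $\alpha(L'\cap\cX_{j+\nu})\subset
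L_j$ for all $j\geq0$. So $\alpha$ is continuous, and hence a
homeomorphism.

\medskip
5) \emph{Identifying $L'$.} We now know that $L'$ is simple and
infinite dimensional. The kernel of its action on the finite
dimensional space $\cX/L'$ is a closed ideal of finite codimension,
so it is all of $L'$. Thus $L'$ is a closed ideal of $\cX$. By Lemma
\ref{structure}(b), it contains $\cS$, and by simplicity $L'=\cS$.

So $L$ is isomorphic to the closure of $\cX(\uN)^{(2)}$. The form
$\omega$ is admissible for the finite $\un$ of the chosen $S$. \qed

\subsection{Proof of Corollary \ref{graded}}
The algebra $L=\prod_i\fg_i$ is linearly compact. It is not abelian,
since otherwise every graded subspace of $\fg$ would be an ideal. Let
$J$ be a non-zero closed ideal of $L$. The lowest homogeneous
components of its elements span a non-zero graded ideal of $\fg$,
hence all of $\fg$. Since $J$ is closed, $J=L$. So $L$ is simple, and
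Theorem \ref{main} applies. \qed

\end{document}
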